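\documentclass{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{con}[thm]{Construction}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{warn}[thm]{Warning}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}[1]{[\![#1]\!]}
\DeclareMathOperator{\Kh}{Kh}
\DeclareMathOperator{\CKh}{CKh}
\newcommand{\rKh}{\widetilde{\Kh}}
\DeclareMathOperator{\slk}{sl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\idd}{id}

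\title{The flype map and an effective transverse invariant in Khovanov homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We define an invariant $\upsilon$ of transverse knots, lying in homological degree two of reduced integral Khovanov homology, and prove that it is effective. For every $p$, the divisibility of $\upsilon$ distinguishes $p+1$ transverse representatives of a pretzel knot with the same self-linking number. This answers the question of whether Khovanov homology carries an effective transverse invariant. The class also distinguishes the closed $3$-braids of Birman and Menasco, and all maximal representatives of positive twist knots. The proofs adapt Chen and Yang's comparison of algebraic and topological identifications to flypes and to motions of the basepoint.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

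\section{Introduction}

\subsection{Transverse invariants from Khovanov homology}

A transverse knot in the standard contact $S^3$ has two classical invariants, its smooth type and its self-linking number $\slk$. An invariant is \textit{effective} if it separates two transverse knots whose classical invariants agree. Knot Floer homology and knot contact homology both provide effective invariants \cite{NOT,Ng}.

The first candidate, however, came from Khovanov homology: it is Plamenevskaya's class $\psi$ \cite{Pla}. Whether Khovanov homology provides an effective invariant has been an open question since her work. Lipshitz, Ng and Sarkar \cite{LNS} proved that $\psi$ is unchanged by negative flypes, which are the main source of examples. Their filtered and cohomotopy refinements, and Collari's invariants \cite{Col}, are to our knowledge not known to be effective. The annular refinement of Hubbard and Saltz \cite{HS} separates some braids related by flypes, but it is not a transverse invariant.

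All of these constructions start from the oriented resolution of a closed braid, in homological degree zero. We move up two degrees. Definition \ref{def:ups} assigns to a braid word $w$ an explicit cocycle, a sum over pairs of positive letters. Its class accompanies $\psi$ in the reduced integral Khovanov homology of the closure:
\[\psi(w)\in\rKh^{0,\,\slk+1}(w),\qquad \upsilon(w)\in\rKh^{2,\,\slk+5}(w).\]

\begin{thm}\label{thm:inv}
If the closures of $w$ and $w'$ are transversely isotopic knots, then there is an isotopy between them whose induced map takes $(\psi(w),\upsilon(w))$ to $\pm(\psi(w'),\upsilon(w'))$.
\end{thm}

For an element $a$ of a finitely generated abelian group $A$, let $\dv(a)\geq0$ generate the subgroup $\{\phi(a)\mid\phi\colon A\to\Z\}$ of $\Z$. By Theorem \ref{thm:inv}, $\dv(\upsilon)$ is a numerical invariant of transverse knots. Our main theorem says that it is effective.

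\begin{thm}\label{thm:main}
Let $p\geq1$ and $k=2p+1$. The pretzel knot $P(k,-k,-k-1)$ has transverse representatives $T_0,\dots,T_p$, all with $\slk=-1$, such that
\[\dv(\upsilon(T_i))=2i.\]
Moreover, $\upsilon(T_0)=0$.
\end{thm}

For $p=1$, the theorem says that $\upsilon$ vanishes for exactly one of the braids
\[\sigma_3^{2}\sigma_2\sigma_3^{-1}\sigma_1^3\sigma_2\sigma_1^{-3}\qquad\text{and}\qquad\sigma_3^{-1}\sigma_2\sigma_3^{2}\sigma_1^3\sigma_2\sigma_1^{-3}.\]
Ng, Ozsv\'ath and Thurston showed that this knot type is transversely non-simple by a computer calculation in knot Floer homology \cite{NOT}. The calculations below are done by hand, for all $p$ at once.

\begin{warn}
We do not decide whether $\psi$ itself is effective. It takes the same value on the transverse knots that we distinguish.
\end{warn}

\subsection{Algebraic and topological identifications}

Chen and Yang \cite{CY} studied isotopies that turn a diagram over or sweep a strand across it. Over $\mathbb F_2$, they proved that the induced map, the \textit{topological} identification, is homotopic to the \textit{algebraic} one that simply matches up resolutions. A flype turns over only part of a diagram, and one can ask for a similar description of its map.

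\begin{con}\label{con:flype}
Let $w=w_1w_2w_3$ be a braid word on $n\geq2$ strands, and put
\[w^+=w_1\,\sigma_n^{2}\,w_2\,\sigma_n^{-1}\,w_3,\qquad w^-=w_1\,\sigma_n^{-1}\,w_2\,\sigma_n^{2}\,w_3.\]
The closures of these $(n+1)$-braids are related by a \textit{negative flype}, which rotates the tangle $\sigma_n^2$ by $\pi$. We call the induced map the \textit{flype map}.
\end{con}

\begin{thm}\label{thm:flype}
With a suitable overall sign, the flype map takes $\psi(w^+)$ to $\psi(w^-)$ and takes $\upsilon(w^+)$ to $\upsilon(w^-)+2g(\psi(w))$. Here $g\colon\rKh(w)\to\rKh(w^-)$ is the map of bidegree $(2,4)$ defined in Section \ref{sec:flype}.
\end{thm}

Turning over the whole closed braid and reversing its orientation gives the closure of the reversed word $w^r$, known as the \textit{transverse mirror}. The two classes behave differently here as well.

\begin{thm}\label{thm:mirror}
If the closure of $w$ is a knot, then the map induced by turning it over takes $(\psi(w),\upsilon(w))$ to $\pm(\psi(w^r),-\upsilon(w^r))$.
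\end{thm}

\subsection{Consequences for closed $3$-braids and twist knots}

When a knot has few symmetries, one can compare the classes $\upsilon$ themselves and not only their divisibilities. Ozsv\'ath and Stipsicz used naturality in this way in knot Floer homology \cite{OSt}.

\begin{thm}\label{thm:nat}
The pair $(\psi,\upsilon)$, taken up to sign and up to maps induced by isotopies, distinguishes the following transverse knots.
\begin{enumerate}[i.]
\item The closures of $\sigma_2^{a_2+1}\sigma_1^{a_1}\sigma_2^{-1}\sigma_1^{a_3}$ and $\sigma_2^{-1}\sigma_1^{a_1}\sigma_2^{a_2+1}\sigma_1^{a_3}$, where $a_1,a_2,a_3\geq2$ are distinct, exactly one of them is even, and $\sum1/a_i<1$.
\item Any two distinct transverse representatives with $\slk=1$ of the positive twist knot of determinant $4p+3$, for $p\geq1$.
\end{enumerate}
\end{thm}

Part i includes the original examples of Birman and Menasco \cite{BM}, who distinguished them by braid foliations, without an invariant. The knots in part ii were classified by Etnyre, Ng and V\'ertesi \cite{ENV}. The new point in both parts is that Khovanov homology detects the difference.

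\subsection{Strategy}

The main idea that we take from \cite{CY} is the following. An isotopy can often be cut into local steps, each involving one of the original crossings. Rigidity of tangle invariants then makes its map filtered with respect to the cube of resolutions. If all crossings are involved, a filtered map of degree zero is diagonal, and so it is determined by crossingless diagrams. A related filtration appears in \cite{MWW}. We need this argument over $\Z$, because the correction term in Theorem \ref{thm:flype} is even. We also need it when some crossings are left out.

Like $\psi$ \cite{Pla}, the class $\upsilon$ is natural under deleting positive letters. The filtration shows that isotopy maps commute with these deletions. This reduces Theorem \ref{thm:inv} to torus links, where $\upsilon$ generates an infinite cyclic group by a calculation of Sto\v si\'c \cite{Sto}. The diagonal form of the map fixes the sign of $\upsilon$ relative to $\psi$.

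For Theorem \ref{thm:flype}, rigidity lets us replace the flype map by an explicit algebraic one. That map exchanges the two letters of $\sigma_n^2$, and $\upsilon$ is antisymmetric in them. Iterating the formula reduces Theorem \ref{thm:main} to a linear recursion.

\subsection*{Outline of the paper}
Section \ref{sec:bg} fixes conventions. Section \ref{sec:carry} compares algebraic and topological identifications over $\Z$. In Section \ref{sec:ups} we define $\upsilon$ and prove Theorems \ref{thm:inv} and \ref{thm:mirror}. Theorems \ref{thm:flype}, \ref{thm:main} and \ref{thm:nat} are proved in Sections \ref{sec:flype}, \ref{sec:pretzel} and \ref{sec:nat}, respectively. Section \ref{sec:disc} raises some questions.

\section{Background}\label{sec:bg}

\subsection{Conventions for Khovanov homology}

We work over $\Z$. Let $V=\Z[X]/(X^2)$, with $\Delta(1)=1\otimes X+X\otimes1$, $\Delta(X)=X\otimes X$, $\deg1=1$ and $\deg X=-1$ \cite{Kho00}.

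Let $D$ be an oriented diagram. For a set $S$ of crossings, let $D_S$ be the resolution that is unoriented at $S$ and oriented elsewhere. Introduce anticommuting variables $e_c$, one for each crossing, and let $e_S$ be the product of those in $S$. Then
\[\CKh(D)=\bigoplus_Se_S\,V^{\otimes\pi_0(D_S)},\qquad d=\sum_{c\text{ positive}}e_c\,s_c+\sum_{c\text{ negative}}\frac{\partial}{\partial e_c}\,s_c,\]
where $s_c$ is the saddle map at $c$. The homological degree $h$ is the number of positive crossings in $S$ minus the number of negative ones. The quantum degree is $q=\deg+h+\operatorname{writhe}(D)$. We write $\bX$ for the labeling of all circles of a resolution by $X$.

If $D$ has a basepoint, the reduced complex is the subcomplex in which the marked circle is labeled $X$, with $q$ raised by one. Its homology is $\rKh(D)$. We regard $D$ as a diagram on $S^2$, and placing the basepoint at infinity turns it into a $1$-$1$ tangle.

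Braid words are read from bottom to top, and $c<c'$ means that the letter $c$ comes before $c'$. The $i$th \textit{column} consists of the letters $\sigma_i^{\pm1}$. We close braids so that the last strand is innermost, and we put the basepoint at the bottom end of one of the strands. The self-linking number is the writhe minus the number of strands.

Deleting some positive letters gives a quotient map $\pi$ of complexes, and inserting negative letters gives an inclusion $\iota$. We also need one calculation from the literature.

\begin{lem}[\cite{Sto}]\label{lem:stosic}
Let $4\leq a\leq b$ and $s=(a-1)(b-1)-1$. The positive torus link $T(a,b)$ has $\Kh^{1,*}=0$ and $\Kh^{2,s+4}\cong\Z$.
\end{lem}

\subsection{Tangle invariants}

We write $\br{T}$ for Bar-Natan's complex of a tangle diagram $T$, over the category of dotted cobordisms in which two dots on one component give zero \cite{BN05}. Closed circles are replaced by factors of $V$ \cite{BN07}. Sliding a dot through a crossing changes its sign, up to homotopy. Hence isotopy maps commute with dots up to sign and homotopy.

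\begin{lem}[\cite{Jac,Kho06,BN05}]\label{lem:funct}
A tangle cobordism induces a chain map. Up to sign and homotopy, this map depends only on the isotopy class of the cobordism rel boundary.
\end{lem}

Call a tangle \textit{simple} if it is built from a crossingless tangle without closed components by repeatedly attaching a crossing to two adjacent endpoints. Braids and rational tangles are simple.

\begin{lem}[\cite{Kho06}, {\cite[Section 8]{BN05}}]\label{lem:rigid}
Attaching a crossing to two adjacent endpoints is an equivalence of homotopy categories of complexes. Consequently, if $T$ is simple, any two homogeneous homotopy equivalences from $\br T$ to a given complex agree up to sign and homotopy.
\end{lem}

\subsection{Twist regions}

Let $I$ and $E$ be the two crossingless matchings of four points. Write $s$ for the saddle between them in either direction, and $x,y$ for dots on the two arcs of $E$. Thus $(y-x)s=0$ and $s(y-x)=0$, and $s^2=y+x$ on $E$. The standard simplification of twist regions \cite{Kho00,BN07} identifies $\br{\sigma^k}$ and $\br{\sigma^{-k}}$ with
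\begin{align*}
\cP_k&\colon\quad I\xrightarrow{s}E\xrightarrow{y-x}E\xrightarrow{y+x}\cdots\longrightarrow E,\\
\cN_k&\colon\quad E\longrightarrow\cdots\xrightarrow{y+x}E\xrightarrow{y-x}E\xrightarrow{s}I.
\end{align*}
In $\cP_k$, the term $I$ has bidegree $(0,k)$ and the copies of $E$ have bidegrees $(j,k+2j-1)$ for $1\leq j\leq k$. The bidegrees in $\cN_k$ are the negatives of these.

For even $m\geq0$, a twist region with $m$ positive crossings between oppositely oriented strands has complex
\[\cC_m\colon\quad E_0\xrightarrow{y-x}E_1\xrightarrow{y+x}E_2\longrightarrow\cdots\xrightarrow{y-x}E_{m-1}\xrightarrow{s}I.\]
Here $E_i$ is a copy of $E$ in bidegree $(i,2i+1)$, and $I$ has bidegree $(m,2m)$. In particular $\cC_0=I$, and $\cC_2$ is the complex of a positive \textit{clasp}. There are two chain maps
\[f,\,g\colon\cC_m\longrightarrow\cC_{m+2}.\]
The map $f$, of bidegree $(0,0)$, is the identity on each $E_i$ and is the saddle $I\to E_m$. The map $g$, of bidegree $(2,4)$, consists of the identities $E_i\to E_{i+2}$ and $I\to I$. They satisfy $fg=gf$.

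\section{Isotopies that carry crossings}\label{sec:carry}

This section adapts the argument of \cite[Section 4]{CY} to integer coefficients and to subsets of the crossings.

\begin{defn}
Let $M$ be a set of crossings in a tangle diagram. An isotopy \textit{carries} $M$ if, apart from planar isotopies, it is a composite of steps of two kinds:
\begin{enumerate}[i.]
\item isotopies supported away from $M$;
\item isotopies supported in a simple subtangle containing exactly one crossing of $M$, which move a small ball around that crossing rigidly and return its equatorial disk to the projection plane, possibly upside down.
\end{enumerate}
\end{defn}

Such an isotopy from $D$ to $D'$ induces an isotopy $D_v\to D'_v$ for each resolution $v\in\{0,1\}^M$.

\begin{exmp}\label{ex:carry}
Sweeping a strand over or under a subtangle carries the crossings of the subtangle, since each of them takes part in a single Reidemeister III move.

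Rotating a subtangle by $\pi$ about an axis in the plane also carries its crossings. Following \cite[Construction 4.3]{CY}, cut it along the axis into elementary slices and insert a half twist and its inverse at each cut. Then turn the slices over one at a time. A slice with a crossing forms a braid together with its two neighboring half twists.
\end{exmp}

\begin{lem}\label{lem:filter}
Suppose that an isotopy from $D$ to $D'$ carries $M$. Its map is homotopic to a map that does not decrease the $\{0,1\}^M$-grading. The diagonal component of the latter at $v$ is, up to sign and homotopy, the map of the isotopy $D_v\to D_v'$.
\end{lem}

\begin{proof}
The conclusion is preserved by composition and by gluing on a fixed tangle, and it is clear for steps of the first kind. So consider a step $N\to N'$ of the second kind. Resolving the crossing in $M$ presents $\br N$ as the cone of a saddle $s\colon\br{N_0}\to\br{N_1}$, and $\br{N'}$ as the cone of a saddle $s'$.

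Let $R_0,R_1$ be the maps of the two induced isotopies. The saddle may be performed before or after the isotopy, so $s'R_0\simeq\pm R_1s$ by Lemma \ref{lem:funct}. A choice of homotopy gives a triangular chain map $\br N\to\br{N'}$ with diagonal entries $R_0$ and $\pm R_1$. It is a homotopy equivalence because its diagonal entries are. By Lemma \ref{lem:rigid}, it agrees with the map of the step up to sign and homotopy.
\end{proof}

The oriented resolution of a set of positive crossings is the initial vertex of its cube. For negative crossings it is the final vertex. This gives the following.

\begin{cor}\label{cor:commute}
If an isotopy between closed braids carries a set of positive letters, its map commutes with the corresponding $\pi$, up to sign and homotopy. The same holds for negative letters and $\iota$.
\end{cor}

Now suppose that an isotopy of $1$-$1$ tangles carries all crossings of $D$ onto all crossings of $D'$. Matching the crossings, and the components of corresponding resolutions, defines the algebraic identification $\eta\colon\br D\to\br{D'}$. The complex $\br D$ is a tensor product over the connected pieces $D_0,\dots,D_r$ of the diagram, where $D_0$ contains the endpoints.

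\begin{prop}\label{prop:algtop}
In this situation the map of the isotopy is homotopic to $\pm\eta\circ(\idd\otimes\lambda_1\otimes\dots\otimes\lambda_r)$, where each $\lambda_i$ is either the identity or the automorphism $(-1)^{\lfloor q/2\rfloor}$ of $\CKh(D_i)$.
\end{prop}

\begin{proof}
Assign $V$ to the arc of each resolution as well as to its circles. This loses no information, since the endomorphism ring of an arc is $V$. Take the filtered map of Lemma \ref{lem:filter}, and let $\varphi$ be its composite with $\eta^{-1}$. Since $\varphi$ has homological degree zero, it preserves each vertex $v$ of the cube.

At $v$, it fixes $1\otimes\dots\otimes1$ up to a sign $\kappa_v$, for degree reasons. It also commutes with the dot on each component $\gamma$, up to a sign $\kappa_{v,\gamma}$. So it multiplies a labeling by $\kappa_v\prod\kappa_{v,\gamma}$, where the product runs over the components labeled $X$.

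Now use that $\varphi$ commutes with the edge maps. The formulas for multiplication and $\Delta$ show that the three components taking part in a saddle have the same sign, and that all other components keep their signs. Hence $\kappa_{v,\gamma}$ depends only on the piece $D_i$ containing $\gamma$. It is $+1$ on $D_0$, because the isotopy fixes the endpoints.

Compose $\varphi$ with $(-1)^{\lfloor q/2\rfloor}$ on each piece where this sign is $-1$. All $\kappa_{v,\gamma}$ are then $+1$. Since the edge maps are nonzero, $\kappa_v$ is then independent of $v$.
\end{proof}

\begin{cor}\label{cor:pointed}
Rotating a $1$-$1$ tangle by $2\pi$ about its axis induces $\pm\idd$. An isotopy of pointed links in $S^3$ induces a map on $\rKh$ that is well defined up to sign and depends only on the homotopy class of the isotopy. Loops of rigid rotations of $S^3$ act by $\pm\idd$.
\end{cor}

\begin{proof}
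The rotation by $2\pi$ commutes with all isotopies, so we may assume that the diagram is connected. The first claim then follows from Example \ref{ex:carry} and Proposition \ref{prop:algtop}. Given an isotopy of pointed links, compose it with a path in $SO(4)$ that holds the basepoint and its tangent direction fixed. The result is an isotopy of $1$-$1$ tangles, unique up to homotopy and full rotations about the axis.
\end{proof}

\section{The class $\upsilon$}\label{sec:ups}

Let $c<c'$ be positive letters in the same column of a word $w$. The resolution indexed by $\{c,c'\}$ has one circle that lies between $c$ and $c'$ and avoids the closing arcs. Let $Y_{cc'}$ label this circle by $1$ and all others by $X$.

\begin{defn}\label{def:ups}
Let $C_i$ be the set of positive letters in the $i$th column of $w$. Put $\psi(w)=\bX$ on the oriented resolution, as in \cite{Pla}, and
\[\upsilon(w)=\sum_i\sum_{\substack{c,c'\in C_i\\c<c'}}e_ce_{c'}\,Y_{cc'}\;+\;\sum_i\sum_{\substack{c\in C_i,\ c'\in C_{i+1}\\c<c'}}e_ce_{c'}\,\bX.\]
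\end{defn}

Every circle through the bottom of the braid is labeled $X$. So $\upsilon(w)$ lies in the reduced complex, where it has bidegree $(2,\slk+5)$. The maps $\pi$ and $\iota$ preserve both $\psi$ and $\upsilon$ at the chain level.

\begin{lem}
The chain $\upsilon(w)$ is a cocycle.
\end{lem}

\begin{proof}
Negative letters do not contribute to $d\upsilon$, so we examine triples of positive letters.

Suppose that $c<c'<c''$ lie in one column. Let $Y$ and $Y'$ be the labelings with a single $1$, placed between $c$ and $c'$ and between $c'$ and $c''$, respectively. The component of $d\upsilon$ is
\[e_{c''}e_ce_{c'}\,Y+e_ce_{c'}e_{c''}\,Y'+e_{c'}e_ce_{c''}\,(Y+Y')=0.\]

Next suppose that $c<c'$ lie in $C_i$ and $b\in C_{i\pm1}$. Write $[\,\cdot\,]$ for the indicator of a condition. The first sum in $\upsilon$ contributes $[c<b<c']\,e_be_ce_{c'}\bX$. The second contributes
\[\big([c<b]\,e_{c'}e_ce_b+[c'<b]\,e_ce_{c'}e_b\big)\bX\quad\text{or}\quad\big([b<c]\,e_{c'}e_be_c+[b<c']\,e_ce_be_{c'}\big)\bX,\]
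according as $b\in C_{i+1}$ or $b\in C_{i-1}$. Both expressions equal $-[c<b<c']\,e_be_ce_{c'}\bX$.

Every remaining term of $d\upsilon$ merges two circles labeled $X$, and so vanishes.
\end{proof}

\begin{exmp}\label{ex:hopf}
The unreduced homology of the Hopf link $\sigma_1^2$ is free. The classes $\psi$ and $\upsilon$ generate $\Kh^{0,0}\cong\Z$ and $\Kh^{2,4}\cong\Z$.
\end{exmp}

\begin{lem}\label{lem:torus}
Let $W$ be a positive word representing a positive power of the full twist on at least four strands. Then $\rKh^{2,\slk+5}(W)$ is infinite cyclic and is generated by $\upsilon(W)$.
\end{lem}

\begin{proof}
Put $s=\slk(W)$, and let $H^{i,j}=\rKh^{i,j+1}(W)$. Multiplication by $X$ at the basepoint gives exact sequences
\[\Kh^{0,s+2}\to H^{0,s}\to H^{1,s+2}\to\Kh^{1,s+2},\qquad H^{1,s+2}\to H^{2,s+4}\to\Kh^{2,s+4}.\]
The group $H^{0,s}$ is generated by $\psi$. On the oriented resolution, the alternating sum of the labelings with a single $1$ is a cocycle that maps to $\pm\psi$. By Lemma \ref{lem:stosic}, it follows that $H^{1,s+2}=0$ and that $H^{2,s+4}$ embeds in $\Z$.

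Delete all letters except two in one column. By Example \ref{ex:hopf}, this takes $\upsilon(W)$ to a basis element of a free abelian group. So $\upsilon(W)$ is a generator.
\end{proof}

Consider the following moves on pointed words.
\begin{enumerate}[(M1)]
\item Cancel $\sigma_i^{\pm1}\sigma_i^{\mp1}$.
\item Commute two consecutive letters whose columns differ by at least two.
\item Replace $\sigma_i\sigma_{i+1}\sigma_i$ by $\sigma_{i+1}\sigma_i\sigma_{i+1}$.
\item Replace $\sigma_iv$ by $v\sigma_i$, sliding the basepoint along its strand past the letter.
\item Replace $v\sigma_n$ by the $n$-strand word $v$, when the basepoint is not on strand $n+1$.
\end{enumerate}

\begin{prop}\label{prop:moves}
If one of these moves takes $w$ to $w'$, its map $\Phi$ takes $(\psi(w),\upsilon(w))$ to $\pm(\psi(w'),\upsilon(w'))$.
\end{prop}

\begin{proof}
Move (M2) does not change the cocycles. For (M1), we only need the Reidemeister II map on summands where the negative letter has its oriented resolution. There it is the identity if the positive letter also has its oriented resolution, and zero otherwise. For (M5), the Reidemeister I map kills the terms containing the variable of $\sigma_n$. On the other terms it extracts the coefficient of $X$ on the last circle. The claim follows for these three moves.

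Moves (M3) and (M4) carry all the letters that they do not involve. This is clear unless the basepoint passes through the crossing in (M4). In that case, the isotopy of $1$-$1$ tangles sweeps the other strand of the crossing over or under the rest of the diagram, and Example \ref{ex:carry} applies. By Corollary \ref{cor:commute} for $\iota$, we may therefore assume that $w$ is positive.

Let $w$ have $n$ strands. Add two more, and put $H=\sigma_{n+1}^2$. Choose a positive word $Z$ such that $W=wHZ$ represents a power of the full twist. The move takes $W$ to a word $W'$ representing the same central braid. By Lemma \ref{lem:torus}, it takes $\upsilon(W)$ to $\pm\upsilon(W')$. Deleting the letters of $Z$ and using Corollary \ref{cor:commute}, we find that it takes $\upsilon(wH)$ to $\pm\upsilon(w'H)$.

The closure of $wH$ is the split union of the closure of $w$ and a Hopf link in a small disk. Its reduced homology is $\rKh(w)\otimes\Kh(\sigma_1^2)$, and
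\[\upsilon(wH)=\upsilon(w)\otimes\psi(\sigma_1^2)+\psi(w)\otimes\upsilon(\sigma_1^2).\]
The isotopy for $wH$ is the isotopy for $w$, interrupted by steps in which a strand passes over or under this disk. Proposition \ref{prop:algtop} applies to each such step. So the map for $wH$ is $\pm\Phi\otimes\lambda$, where $\lambda$ is the identity or $(-1)^{\lfloor q/2\rfloor}$. In either case $\lambda$ fixes both classes in Example \ref{ex:hopf}. Comparing their coefficients proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:inv}]
Moves (M1)--(M3) generate the braid relations. Together with (M4), they allow a letter of either sign to be moved from the bottom of the word to the top. Since the closure is a knot, repeating this slides the basepoint to any strand. By the transverse Markov theorem \cite{OSh,Wri}, the pointed words $w$ and $w'$ are thus related by (M1)--(M5) and their inverses. Now apply Proposition \ref{prop:moves}.
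\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mirror}]
By Proposition \ref{prop:moves}, we may put the basepoint on the first strand. Up to a rotation of the plane, turning the diagram over rotates the $1$-$1$ tangle by $\pi$ about its axis. The diagram is connected, so the induced map is $\pm\eta$ by Proposition \ref{prop:algtop}. Clearly $\eta\psi(w)=\psi(w^r)$.

For $i<j$, put $Z_{ij}=\sum_{c\in C_i,\,c'\in C_j}e_ce_{c'}\bX$. Since $\eta$ reverses the order of the letters,
\[\eta\upsilon(w)=-\upsilon(w^r)+\sum_iZ_{i,i+1}.\]
For $j>i$, consider the chain $\sum_{c\in C_i}e_c$ with label $1$ on strand $j+1$ and $X$ elsewhere. Its differential is $-Z_{ij}-Z_{i,j+1}$, because the terms with two letters in $C_i$ cancel in pairs. On $n$ strands we have $Z_{in}=0$, so every $Z_{ij}$ is a coboundary by downward induction on $j$.
\end{proof}

\section{The flype map}\label{sec:flype}

We use the notation of Construction \ref{con:flype}, with the basepoint on one of the first $n$ strands. In the closure of $w$, the short arcs of strand $n$ just before and just after $w_2$ face each other across the innermost region. Draw them as a tangle $I$ of two vertical arcs. The first is on the left and points up, and the second is on the right and points down.

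In the closure of $w^\pm$, this tangle is replaced by a tangle $t^\pm$, made of the three new letters and strand $n+1$. We normalize Conway's fractions so that the vertical braid $\sigma^k$ has fraction $1/k$. Then $t^+$ and $t^-$ have fraction $\frac12-1=-\frac12$. So both are isotopic to the vertical positive clasp, whose complex is $\cC_2$.

\begin{lem}\label{lem:clasp}
There are homotopy equivalences $\theta^\pm\colon\br{t^\pm}\to\cC_2$ such that
\[\theta^\pm\psi(w^\pm)=f\psi(w),\qquad\theta^\pm\upsilon(w^\pm)=f\upsilon(w)\pm g\psi(w).\]
\end{lem}

\begin{proof}
In $t^+$, let $r$ and $r'$ be the lower and upper letters of $\sigma_n^2$, and let $c$ be the negative letter. Let $x_1,x_2$ be dots on the left and right arcs of $I$, and let $x,y$ be dots on the lower and upper arcs of $E$. The complex $\br{t^+}$, in degrees $-1$ to $2$, is
\[e_cI\ \to\ (I\otimes V)\oplus e_ce_rE\oplus e_ce_{r'}E\ \to\ e_rI\oplus e_{r'}I\oplus e_ce_re_{r'}(E\otimes V)\ \to\ e_re_{r'}(I\otimes V).\]
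We write maps as if they acted on an element $z$ of $I$ or $E$. The differential is
\begin{align*}
d(e_cz)&=z\otimes X+x_2z\otimes1-e_c(e_r+e_{r'})sz,\\
d(z\otimes1)&=(e_r+e_{r'})z,\qquad d(z\otimes X)=(e_r+e_{r'})x_1z,\\
d(e_ce_rz)&=e_r\,sz+e_ce_re_{r'}(z\otimes X+yz\otimes1),\\
d(e_ce_{r'}z)&=e_{r'}\,sz-e_ce_re_{r'}(z\otimes X+xz\otimes1),\\
d(e_{r'}z)&=-d(e_rz)=e_re_{r'}(z\otimes X+x_1z\otimes1),\\
d(e_ce_re_{r'}z\otimes a)&=e_re_{r'}\,sz\otimes a\qquad(a\in V).
\end{align*}
Define $\theta^+$ by the following rules, and by zero on the remaining summands:
\begin{align*}
z\otimes X&\mapsto sz, & e_ce_rz&\mapsto z &&\text{in }E_0,\\
e_ce_re_{r'}z\otimes1&\mapsto z, & e_ce_re_{r'}z\otimes X&\mapsto-xz&&\text{in }E_1,\\
e_re_{r'}z\otimes1&\mapsto z, & e_re_{r'}z\otimes X&\mapsto-x_1z&&\text{in }I.
\end{align*}
Substitution, using $(y-x)s=0$ and $x_1s=sx$, shows that $\theta^+$ is a chain map. It is split surjective in each degree. Its kernel has eight summands, which cancel in pairs along the invertible components
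\[e_cI\to I\otimes X,\quad I\otimes1\to e_rI,\quad e_ce_{r'}E\to e_ce_re_{r'}E\otimes X,\quad e_{r'}I\to e_re_{r'}I\otimes X.\]
So $\theta^+$ is a homotopy equivalence.

We have $\psi(w^+)=\psi(w)\otimes X$ and
\[\upsilon(w^+)=\upsilon(w)\otimes X+e_re_{r'}\,\psi(w)\otimes1+(\text{terms in }e_rI\oplus e_{r'}I).\]
This gives the formulas for $\theta^+$.

The resolutions of $t^-$ are the reflections of those of $t^+$ in a vertical line, and this reflection preserves $\cC_2$. Define $\theta^-$ by the reflected formulas, where $r$ and $r'$ still denote the lower and upper letters. These letters now lie along the right arc, which points down, so $r'$ comes first in the word $w^-$. The middle term of $\upsilon(w^-)$ is therefore $e_{r'}e_r\,\psi(w)\otimes1$, and it maps to $-g\psi(w)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flype}]
The flype is an isotopy from the simple tangle $t^+$ to $t^-$. By Lemma \ref{lem:rigid}, its map is homotopic to $\pm(\theta^-)^{-1}\theta^+$. Lemma \ref{lem:clasp} gives the result, where the map $g$ in the statement is induced by $(\theta^-)^{-1}g$.
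\end{proof}

We now apply Construction \ref{con:flype} repeatedly within one twist region.

\begin{con}\label{con:u}
For a finite sequence of signs $\eps$, define words $u^n_\eps$ recursively by
\[u^n_\emptyset=\sigma_n,\qquad u^n_{+\eps}=u^{n+1}_\eps\,\sigma_{n+1}\sigma_n\sigma_{n+1}^{-1},\qquad u^n_{-\eps}=\sigma_{n+1}^{-1}\sigma_n\sigma_{n+1}\,u^{n+1}_\eps.\]
If $\eps$ has length $p$, the recursion ends in a letter $u_\emptyset^{n+p}$, which we call \textit{innermost}. Fix words $v,v'$ on $n$ strands, and put
\[w_\eps=u_\eps^n\,v\,\sigma_n\,v'.\]
This is a word on $n+p+1$ strands. We place its basepoint on one of the first $n$.
\end{con}

Appending a sign to the end of $\eps$ is the operation $w\mapsto w^\pm$, with $w_2$ the innermost letter. In particular, $\slk(w_\eps)$ is independent of $\eps$.

Let $Q_\eps$ be the tangle formed by $u^n_\eps$ and the displayed letter $\sigma_n$, with all strands beyond the $n$th closed up. Its four endpoints lie on strand $n$. For this tangle, $E$ denotes the matching in which strand $n$ passes straight through at both places.

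The tangle $Q_\emptyset$ is a clasp with letters $b<b'$. With $x$ the dot at $b$ and $y$ the dot at $b'$, the rules
\begin{equation}\label{eq:base}
z\otimes1\mapsto0,\quad z\otimes X\mapsto z,\quad e_bz\mapsto-z,\quad e_{b'}z\mapsto z,\quad e_be_{b'}z\mapsto z
\end{equation}
define a homotopy equivalence $\br{Q_\emptyset}\to\cC_2$. Let $\psi_0$ and $\upsilon_0$ be the images of $\psi(w_\emptyset)$ and $\upsilon(w_\emptyset)$.

\begin{prop}\label{prop:iterate}
Let $\eps$ have length $p\geq1$. Then $Q_\eps$ is isotopic to a twist region with complex $\cC_{2p+2}$. With a suitable sign, the resulting equivalence sends
\[\psi(w_\eps)\mapsto f^p\psi_0,\qquad\upsilon(w_\eps)\mapsto f^p\upsilon_0+\rho(\eps)\,f^{p-1}g\psi_0,\]
where the integer $\rho(\eps)$ takes exactly the values $-p,-p+2,\dots,p$ as $\eps$ varies.
\end{prop}

\begin{proof}
Regard $u^n_\eps$ as a tangle on strands $n$ and $n+1$ by closing the later strands. Each step of the recursion attaches three crossings, one at a time, to adjacent endpoints. They change a fraction $j$ as follows. The letter $\sigma_{n+1}$ gives $j/(j+1)$. The letter $\sigma_{n+1}^{-1}$, attached along strand $n+2$, gives $-1/(j+1)$. Seen from the $n$th column this tangle is rotated by a right angle, so its fraction is $j+1$. Finally, $\sigma_n$ gives $j+2$. Thus $u^n_\eps$ has fraction $2p+1$ and $Q_\eps$ has fraction $2p+2$, which proves the first claim.

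For the second, we pass from $\eps$ of length $p\geq0$ to $\eps\pm$. Put $m=2p+2$. Let $Q'$ be obtained from $Q_\eps$ by inserting the clasp next to the innermost letter. The maps $\theta^\pm$ identify both $\br{Q_{\eps\pm}}$ with $\br{Q'}\simeq\cC_{m+2}$. The local maps $f,g\colon I\to\cC_2$ therefore induce maps $f',g'\colon\cC_m\to\cC_{m+2}$. We claim that $f'\simeq\pm f$ and $g'\simeq\pm g$.

The groups of homotopy classes of maps $I\to\cC_2$ in bidegrees $(0,0)$ and $(2,4)$ are $\Z f$ and $\Z g$. Indeed, the only maps in these bidegrees are multiples of the saddle and of the identity, and there are no homotopies. The tangles $Q_\eps$ and $Q'$ arise from $I$ and from the clasp by attaching the same sequence of crossings. By Lemma \ref{lem:rigid}, the corresponding groups of maps $\cC_m\to\cC_{m+2}$ are $\Z f'$ and $\Z g'$.

Each of $f,g\colon\cC_m\to\cC_{m+2}$ has an identity component on $E_0$. A homotopy cannot change the coefficient of this identity, since every differential consists of dots or a saddle. So neither map is a proper multiple of another, and the claim follows.

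Choose the sign of the equivalence $\br{Q'}\simeq\cC_{m+2}$ so that $f'\simeq f$. Lemma \ref{lem:clasp} and the relation $fg=gf$ give the stated formulas for $\eps\pm$, with
\[\{\rho(\eps+),\rho(\eps-)\}=\{\rho(\eps)+1,\rho(\eps)-1\},\qquad\rho(\emptyset)=0.\]
By Lemma \ref{lem:rigid}, the equivalence so constructed agrees up to sign with the one induced by the isotopy.
\end{proof}

\begin{exmp}\label{ex:annulus}
Let $v$ and $v'$ be empty, and put the basepoint on strand $n$. Both arcs of $E$ lie on the marked circle, so the maps $E_i\to E_{i+1}$ vanish on the reduced complex. For $p\geq1$, the classes $f^p\psi_0$ and $f^{p-1}g\psi_0$ are the labelings $\bX$ of $E_0$ and $E_2$, and both have infinite order.

The class $\upsilon_0$ is the labeling $Y_{bb'}$ of $I$, which the saddle takes to $\bX$. Hence $f^p\upsilon_0=f^{p-1}g\psi_0$, and $\upsilon(w_\eps)$ is $\rho(\eps)+1$ times this class. In particular, $\upsilon$ vanishes for exactly one of $u^1_+\sigma_1$ and $u^1_-\sigma_1$.
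\end{exmp}

\section{Pretzel knots}\label{sec:pretzel}

In this section we prove Theorem \ref{thm:main}. Fix $p\geq1$, and put $k=2p+1$ and $m=k+1$. For $\eps$ of length $p$, consider
\[w_\eps=u^2_\eps\,\sigma_1^k\,\sigma_2\,\sigma_1^{-k},\]
with the basepoint on the first strand. All these words have $\slk=-1$. By Proposition \ref{prop:iterate}, their closures are isotopic as oriented knots to $K=P(k,-k,-k-1)$.

The reduced complex of $K$ is obtained by gluing $\cC_m$, $\cP_k$ and $\cN_k$. Let $[i,j,l]$ be the summand formed from their terms in homological degrees $i$, $j$ and $-l$. On this summand,
\[d=d_{\cC}+(-1)^id_{\cP}+(-1)^{i+j}d_{\cN}.\]
In each of the three factors, let $y$ be the dot on the arc of $E$ next to the displayed letter $\sigma_2$. Let $\delta=q-2h$. The summands with $i=m$ and $l=0$ have $h\geq4$ and play no role. The others are as follows.
\[
\begin{array}{ll|l|c}
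&&\text{unmarked circles}&\delta\\\hline
i<m,&j=l=0&\text{one, carrying the dots $x$ and $y$ of $\cC_m$}&2,\ 0\\
i<m,&j,l\geq1&\text{one, carrying every $y$ and no $x$}&2,\ 0\\
i<m,&j\geq1,\ l=0&\text{none}&0\\
i<m,&j=0,\ l\geq1&\text{none}&2\\
i=m,&j,l\geq1&\text{none}&0\\
i=m,&j=0,\ l\geq1&\text{one, carrying no dots}&2,\ 0
\end{array}
\]
When there is an unmarked circle, the label $1$ has $\delta=2$ and the label $X$ has $\delta=0$. Since $\delta=-2$ does not occur, there is no generator in bidegree $(3,4)$. The generators in bidegree $(2,4)$ are the following labelings $\bX$:
\begin{itemize}
\item $\alpha$ in $[2,0,0]$ and $\alpha'$ in $[m,0,k-1]$;
\item $a_{i,j}$ in $[i,j,i+j-2]$, for $i\geq0$, $1\leq j\leq k$ and $2\leq i+j\leq k+2$.
\end{itemize}

\begin{lem}\label{lem:pretzel}
The group $\rKh^{2,4}(K)$ is infinite cyclic and is generated by $\alpha$. In it, $a_{1,1}=2\alpha$ and $a_{0,2}=(p-1)\alpha$.
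\end{lem}

\begin{proof}
There is one relation for each generator with $h=1$ and $\delta=2$. Set $a_{i,k+1}=0$. The label $1$ in $[i,j,i+j-1]$ gives
\begin{equation}\label{eq:pascal}
a_{i+1,j}+(-1)^ia_{i,j+1}+(-1)^{i+j}a_{i,j}=0\qquad(i\geq0,\ 1\leq j\leq k,\ 2\leq i+j\leq k+1).
\end{equation}
The remaining generators lie in $[i,0,i-1]$ for $1\leq i\leq k+1$. In order, they give
\begin{equation}\label{eq:edge}
a_{1,1}=2\alpha,\quad a_{2,1}=-\alpha,\quad a_{i,1}=0\ \ (3\leq i\leq k-1),\quad a_{k,1}=\alpha',\quad a_{k+1,1}=0.
\end{equation}
We use the fourth of these to eliminate $\alpha'$.

Put $\zeta_j=a_{1,j}$, so that $\zeta_{k+1}=0$. Define an operator $L$ on sequences by $(L\xi)_j=\xi_{j+1}+(-1)^j\xi_j$. It satisfies $(L^2\xi)_j=\xi_{j+2}+\xi_j$. The relations \eqref{eq:pascal} with $i\geq1$ eliminate the generators $a_{i,j}$ with $i\geq2$, and give
\[a_{2,j}=(L\zeta)_j,\qquad a_{i,j}=\pm(L^{i-1}\zeta)_j.\]
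Those with $i=0$ eliminate $a_{0,k},\dots,a_{0,2}$ in turn.

We are left with the generators $\alpha,\zeta_1,\dots,\zeta_k$ and with $k$ relations from \eqref{eq:edge}. For any sequence $\xi$, the conditions $(L^{2t}\xi)_1=0$ for $1\leq t\leq N$ are equivalent to $\xi_{2t+1}=(-1)^t\xi_1$ for $1\leq t\leq N$. Applying this to $\zeta$ and to $L\zeta$, the remaining relations become
\[\zeta_{2t+1}=2(-1)^t\alpha\quad(0\leq t\leq p-1),\qquad\zeta_{2t+2}-\zeta_{2t+1}=-(-1)^t\alpha\quad(0\leq t\leq p).\]
They put no condition on $\alpha$, and they have the unique solution
\[\zeta_{2t+1}=2(-1)^t\alpha,\quad\zeta_{2t+2}=(-1)^t\alpha\quad(0\leq t\leq p-1),\qquad\zeta_k=(-1)^p\alpha.\]
This proves the first claim.

Finally, add the relations \eqref{eq:pascal} with $i=0$ for $j=2t+2$ and $j=2t+3$:
\[a_{0,2t+2}+a_{0,2t+4}=-\zeta_{2t+2}-\zeta_{2t+3}=\begin{cases}(-1)^t\alpha,&0\leq t\leq p-2,\\0,&t=p-1.\end{cases}\]
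Since $a_{0,2p+2}=0$, the alternating sum over $t$ gives $a_{0,2}=(p-1)\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose the equivalences $\br{\sigma_1^k}\to\cP_k$ and $\br{\sigma_1^{-k}}\to\cN_k$ to be the identity on the oriented resolution $I$. For $z$ in $E$, consider the chains
\[U_1(z)=\sum_ce_cz,\qquad U_2(z)=\sum_{c<c'}e_ce_{c'}\,z\otimes1\]
of $\br{\sigma_1^k}$. For degree reasons, each maps to an integer multiple of $z$. The differential on $I$ is $U_1\circ s$, so $U_1(z)\mapsto z$. Moreover,
\[d(e_cz)=\sum_{c'<c}e_{c'}e_c(z\otimes X+xz\otimes1)-\sum_{c'>c}e_ce_{c'}(z\otimes X+yz\otimes1).\]
Summing over $c$ gives $dU_1(z)=U_2((x-y)z)$. The corresponding differential of $\cP_k$ is $y-x$, so $U_2(z)\mapsto-z$.

We now follow the three parts of $\upsilon(w_\emptyset)$, where $w_\emptyset=\sigma_2\sigma_1^k\sigma_2\sigma_1^{-k}$, through \eqref{eq:base} and $f^p$.
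\begin{itemize}
\item The pairs in the first column form $U_2$, and give $-a_{0,2}$.
\item The mixed terms are $\sum_ce_ce_{b'}\bX=-e_{b'}\sum_ce_c\bX$, and give $-a_{1,1}$.
\item The term $e_be_{b'}Y_{bb'}$ gives $\alpha$, after the saddle in $f$.
\end{itemize}
By Lemma \ref{lem:pretzel},
\[f^p\upsilon_0=-(p-1)\alpha-2\alpha+\alpha=-p\,\alpha.\]
Also $f^{p-1}g\psi_0=\alpha$. Proposition \ref{prop:iterate} therefore identifies $\upsilon(w_\eps)$ with $(\rho(\eps)-p)\,\alpha$ in $\rKh^{2,4}(K)=\Z\alpha$. For $0\leq i\leq p$, let $T_i$ be the closure of a word $w_\eps$ with $\rho(\eps)=p-2i$.
\end{proof}

\section{Closed $3$-braids and twist knots}\label{sec:nat}

Let $K$ be a pointed knot. Let $\Sym^+(K)$ be the group of isotopy classes of diffeomorphisms of $(S^3,K)$ that preserve both orientations. A word $w$, together with an isotopy from its closure to $K$, determines a pair $\pm(\psi,\upsilon)$ in $\rKh(K)$. Loops of pointed knots act on such pairs by Corollary \ref{cor:pointed}. By Theorem \ref{thm:inv}, the orbit of the pair depends only on the transverse isotopy class.

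\begin{lem}\label{lem:orbit}
This orbit has at most $|\Sym^+(K)|$ elements.
\end{lem}

\begin{proof}
We may take $K$ to be the closure of $w$. Extending a loop to an ambient isotopy defines a homomorphism from the group of loops to $\Sym^+(K)$. It suffices to show that its kernel fixes $\pm(\psi,\upsilon)$.

For a loop in the kernel, the ambient isotopy can be continued to the identity through diffeomorphisms preserving $K$. During the continuation, the basepoint only slides along $K$. The resulting loop of diffeomorphisms is homotopic to a loop in $SO(4)$ by Hatcher's theorem \cite{Hat}, so it acts by $\pm\idd$. Hence the original loop acts in the same way as sliding the basepoint around $K$ some number of times. This sliding is a composite of moves (M1), (M4) and their inverses, so it fixes the pair by Proposition \ref{prop:moves}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nat}]
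For part i, the two words are related by the flype that rotates $\sigma_2^{a_2+1}$. Their closure $K$ is the Montesinos knot with fractions $1/a_1$, $1/a_3$ and $1+1/a_2$. The $a_i$ are distinct and $\sum1/a_i<1$. By \cite{BZ}, the only nontrivial symmetry of $K$ is therefore the rotation about the circle running through the three tangles. This circle meets $K$ in the tangle with $a_i$ even, so the rotation reverses $K$. Thus $\Sym^+(K)$ is trivial.

By Lemma \ref{lem:orbit}, it remains to show that the flype map does not match the two classes $\upsilon$ up to sign. Put the basepoint on the first strand. The flype carries all positive letters, by Example \ref{ex:carry}. Delete positive letters until $a_1=a_2=a_3=1$, which leaves the words $u^1_+\sigma_1$ and $u^1_-\sigma_1$. If the original classes matched, Corollary \ref{cor:commute} would give an isomorphism matching the classes of these two words. This contradicts Example \ref{ex:annulus}.

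For part ii, consider $w_\eps=u^2_\eps\sigma_1\sigma_2\sigma_1$, where $\eps$ has length $p$ and the basepoint is on the second strand. These words have $\slk=1$, and their closure is the twist knot $K=P(1,1,-2p-2)$. Deleting both letters $\sigma_1$ and using Example \ref{ex:annulus} shows that $f^p\psi_0$ and $f^{p-1}g\psi_0$ have infinite order in $\rKh(K)$. So Proposition \ref{prop:iterate} gives $p+1$ distinct pairs $\pm(\psi,\upsilon)$.

The symmetry group of $K$ is $\Z/2\times\Z/2$ and contains an inversion \cite{Sak}, so $|\Sym^+(K)|=2$. By Lemma \ref{lem:orbit}, our pairs lie in at least $\lceil(p+1)/2\rceil$ orbits. By \cite{ENV}, $K$ has exactly $\lceil(p+1)/2\rceil$ transverse representatives with $\slk=1$. Hence all of them are distinguished.
\end{proof}

\section{Discussion}\label{sec:disc}

\subsection{Comparison to earlier invariants}

Theorem \ref{thm:flype} recovers the invariance of $\psi$ under the flypes of Construction \ref{con:flype}, first proved in \cite{LNS}. It shows that these flypes also preserve $\upsilon$ modulo $2$, so our examples are invisible over $\mathbb F_2$. Although $\psi$ does not detect the flype, it controls the change in $\upsilon$ through the smaller braid $w$.

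All of our examples come from flypes. Other sources of transverse non-simplicity are known, notably cables of torus knots; see \cite[Section 2]{LNS}.

\begin{quest}
Can $\upsilon$ be nonzero for a transverse knot whose self-linking number is not maximal? Can it distinguish transverse knots that the knot Floer invariants of \cite{NOT} do not?
\end{quest}

\subsection{Other classes from torus links}

By Lemma \ref{lem:torus}, $\upsilon$ is the image of a generator in the stable Khovanov homology of torus links. Corollary \ref{cor:commute} applies equally to classes of higher degree. However, the stable groups need not be cyclic, so the proof of Proposition \ref{prop:moves} does not extend directly.

\begin{quest}
Does a transverse knot determine a map from the whole stable homology of torus links to its reduced Khovanov homology? If so, is this map effective over $\mathbb F_2$?
\end{quest}

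\end{document}
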